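# The sharp constant in Escobar's Steklov eigenvalue problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta_n$ be the best constant in the inequality $\sigma_1\ge\beta_n\kappa$ for the first nonzero Steklov eigenvalue of a compact $n$-manifold with $\mathrm{Ric}\ge0$ and boundary principal curvatures at least $\kappa>0$. Escobar proved $\beta_n\ge\frac12$ and conjectured $\beta_n=1$. The conjecture was recently disproved, leaving the value of $\beta_n$ open. We prove that
$$\beta_n=\frac{3n-2}{4(n-1)}\qquad\text{for every } n\ge100.$$
In every dimension $n\ge3$ we prove $\frac12<\beta_n\le\frac{3n-2}{4(n-1)}$, and we show that the upper value is the sharp constant among manifolds whose boundary has mean curvature at least $196\kappa$.

## 1. Introduction

Let $(M^n,g)$ be a smooth compact connected Riemannian manifold with nonempty boundary $\Sigma$ and outward unit normal $\nu$. Write $\mathrm{II}(X,Y)=\langle\nabla_X\nu,Y\rangle$ and $H=\operatorname{tr}\mathrm{II}$. The first nonzero Steklov eigenvalue is
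$$\sigma_1=\inf\Big\{\int_M|\nabla u|^2:\ \int_\Sigma u=0,\ \int_\Sigma u^2=1\Big\}.$$
We consider manifolds with
$$\mathrm{Ric}\ge0,\qquad \mathrm{II}\ge\kappa>0,\tag{1.1}$$
and let $\beta_n$ be the infimum of $\sigma_1/\kappa$ over all of them in dimension $n$.

### Previous results

Payne [P] and Escobar [E1] proved $\beta_2=1$. For $n\ge3$, Escobar proved $\sigma_1>\kappa/2$ [E1] and conjectured $\sigma_1\ge\kappa$ [E2]. Xia and Xiong [XX] proved the conjecture under nonnegative sectional curvature. The improvements of $\kappa/2$ by Duncan and Kumar [DK] and by Liu and Yang [LY] depend on further geometric data.

Sun, Wang and Wang [SWW] disproved the conjecture for $n\ge100$, and Girouard and Hélière [GH] did so for $n=3$. (A version of [SWW] covering all $n\ge3$ is quoted in [GH].) These counterexamples are small perturbations of the Euclidean ball. The best known bounds were therefore
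$$\tfrac12\le\beta_n<1 .$$
Girouard and Hélière posed the problem of determining $\beta_n$, and also its analogue for metrics on the ball. They asked whether $\beta_n=\frac12$.

### New results

Put
$$c_n=\frac{3n-2}{4(n-1)}=\frac34+\frac1{4(n-1)}.$$

**Theorem 1.**

(a) *If $n\ge100$, then $\beta_n=c_n$. The infimum is not attained, and it is unchanged if $M$ is required to be diffeomorphic to a ball.*

(b) *For every $n\ge3$, we have $\frac12<\beta_n\le c_n$.*

The theorem follows from a construction and a matching lower bound.

**Theorem 2.** *For every $n\ge3$ and $\eta>0$, the closed $n$-ball carries a smooth metric with $\mathrm{Ric}>0$, $\mathrm{II}\ge1$, $H\ge1/\eta$ and $\sigma_1<c_n+\eta$.*

**Theorem 3.** *Let $n\ge3$ and assume (1.1).*

(i) *If $\frac{n-2}{n-1}H\ge98\kappa$, then $\sigma_1>c_n\kappa$.*

(ii) *In general, $\sigma_1\ge(c_n-C\kappa r_M)\kappa$, where $r_M$ is the inradius and $C$ is an absolute constant.*

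Since $H\ge(n-1)\kappa$, the hypothesis of (i) is automatic for $n\ge100$. Thus Theorems 2 and 3(i) give Theorem 1(a). They also show that $c_n$ is the sharp constant in every dimension $n\ge3$ under the extra hypothesis $H\ge196\kappa$. The inequality $\beta_n>\frac12$ is deduced from (ii) in Section 5.

We do not prove $\beta_n=c_n$ for $3\le n\le99$. We conjecture that it holds; the formula also gives the correct value $c_2=1$.

### Method

The examples are thin, strongly collapsed balls. As in Lott's treatment of weighted Ricci curvature [L], a small sphere factor acts as a weight.

The lower bound uses Reilly's formula [R]:
$$\int_M\big[(\Delta U)^2-|\nabla^2U|^2-\mathrm{Ric}(\nabla U,\nabla U)\big]=\int_\Sigma\big[2U_\nu\Delta_\Sigma U+HU_\nu^2+\mathrm{II}(\nabla_\Sigma U,\nabla_\Sigma U)\big].\tag{1.2}$$
Escobar applied it to the eigenfunction $u$. We apply it to the solution of a Neumann problem whose source is comparable to $u/\sqrt d$, where $d$ is the distance to $\Sigma$. This dual use of (1.2) follows the method used for Brascamp–Lieb inequalities in [KM].

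Like Xia and Xiong, we also use a Rellich–Pohozaev identity. Their argument needs a bound on $\nabla^2d$, which (1.1) does not provide. We use instead an auxiliary potential whose gradient is controlled by the Ricci bound.

## 2. The examples

In this section $q=n-2$.

**Proposition 2.1.** *Let $\psi>0$ be smooth and even on $I=[-x_0,x_0]$, and put $W=-q\psi''/\psi$. Let $h$ be even and positive in the interior of $I$. Suppose that $h^2$ is smooth on $I$ with simple zeros at $\pm x_0$, and that*
$$-h''+Wh\ge1 .$$
*Let $f\not\equiv0$ be smooth and odd on $I$. Then there is a sequence of metrics on the closed $n$-ball with $\mathrm{Ric}>0$, $\mathrm{II}\ge1$, $\min H\to\infty$ and*
$$\limsup\sigma_1\le\frac{\int_I hf'^2\psi^q\,dx}{\int_I f^2\psi^q\,dx}.\tag{2.1}$$

*Proof.* Fix a small $\eta>0$ and let $\epsilon\to0$. The positive constants $c,C$ do not depend on $\epsilon$.

**The metric.** Define
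$$\phi(t)=t(1+t^2)^{-(1-\epsilon)/2},\qquad j(t)=\frac{t\phi'}{\phi}=\frac{1+\epsilon t^2}{1+t^2}\in[\epsilon,1].$$
Then $0<\phi'\le1$ and
$$-\frac{\phi''}{\phi}=(1-\epsilon)\frac{3+\epsilon t^2}{(1+t^2)^2}\ge\frac{\epsilon(1-\epsilon)}{1+t^2}.\tag{2.2}$$
Define a smooth even function $\omega$ by $\omega(0)=0$ and $\omega'=\phi^{-q}\int_0^t(1-j)\phi^q$. For $t\ge0$,
$$\omega''+qj\,\omega'/t=1-j,\qquad0\le\omega'\le t,\qquad|\omega''|\le q+1.\tag{2.3}$$
Since $(t\phi^q)'=(1+qj)\phi^q$ and $j$ is decreasing, for $t>t_1>0$ we have
$$\frac{\omega'(t)}t\ge\frac{1-j(t_1)}{1+qj(t_1)}\Big(1-\frac{t_1}t\Big).$$
Hence $\omega'/t\to1$ as $t\to\infty$ and $\epsilon\to0$ jointly.

On $I\times\mathbb R^{n-1}$, let $r$ be the radial coordinate of the second factor. Put
$$\ell=\epsilon^2\psi(x),\qquad t=r/\ell,\qquad\Psi=\ell\phi(t),\qquad A=1+\ell^2W\omega(t)-\tfrac12\eta r^2,$$
$$M_\epsilon=\{r^2\le\epsilon^2h(x)^2\},\qquad g=A^2dx^2+dr^2+\Psi^2g_{S^q}.$$
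The function $h^2/(x_0^2-x^2)$ is smooth and positive, so $M_\epsilon$ is a smooth closed ball. Both $A$ and $\Psi/r$ are smooth functions of $(x,r^2)$ equal to $1$ at $r=0$, so $g$ is smooth. By (2.3),
$$A=1+O(r^2),\quad A_x=O(r^2),\quad A_r=r(W\omega'/t-\eta),\quad A_{rr}=W\omega''-\eta.\tag{2.4}$$

**Ricci curvature.** We take derivatives in the base metric $g_0=A^2dx^2+dr^2$. The Ricci tensor of $g$ is block diagonal. Its base block and its eigenvalue on the sphere directions are, respectively,
$$-\frac{A_{rr}}Ag_0-q\frac{\nabla^2\Psi}\Psi,\qquad-\frac{\Delta\Psi}\Psi+(q-1)\frac{1-|\nabla\Psi|^2}{\Psi^2}.$$
Put $\vartheta=dr-r(\psi'/\psi)\,dx$ and $L=-\phi''/(\ell^2\phi)$. By (2.2), $L\ge c/\epsilon$ on $M_\epsilon$. The chain rule gives
$$\frac{\nabla^2\Psi}\Psi=-L\,\vartheta\otimes\vartheta+\frac jr\nabla^2r+(1-j)\frac{\nabla^2\psi}\psi .$$
Here $\nabla^2r=AA_r\,dx^2$ and $\nabla^2\psi=\psi''dx^2+O(r)$. So the base block equals $qL\,\vartheta\otimes\vartheta+S$, where $S$ is uniformly bounded. By (2.3) and (2.4),
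$$S(\partial_x,\partial_x)=-W\omega''+\eta-qj(W\omega'/t-\eta)+(1-j)W+O(\epsilon)=\eta(1+qj)+O(\epsilon).$$
Use the basis $\partial_x+r(\psi'/\psi)\partial_r,\ \partial_r$, whose first vector spans $\ker\vartheta$. The diagonal entries of the block are at least $\eta/2$ and $c/\epsilon$, and the off-diagonal entry is bounded. The block is therefore positive definite for small $\epsilon$.

For the sphere directions, note that
$$|\nabla\Psi|^2=\phi'^2+\Psi^2(1-j)^2\frac{\psi'^2}{A^2\psi^2}\le1+C\Psi^2 .$$
The remaining eigenvalue is thus at least $L-C>0$. These bounds are uniform up to $r=0$, so $\mathrm{Ric}>0$ on $M_\epsilon$.

**Boundary curvature.** Put $\rho=\epsilon h$. The principal curvatures in the meridian and sphere directions are
$$\kappa_1=\frac{-A\rho''+A^2A_r+2A_r\rho'^2+A_x\rho'}{(A^2+\rho'^2)^{3/2}},\qquad\kappa_2=\frac{j/\rho-(1-j)\rho'\psi'/(A^2\psi)}{(1+\rho'^2/A^2)^{1/2}}.$$
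Since $|h'|\le C/h$ and $j\ge\epsilon$, we get $\kappa_2\ge(1-C\epsilon)/(h+C\epsilon)\ge c$.

Near $\pm x_0$ we have $-h''\ge ch^{-3}$. Hence there is $h_1>0$, independent of $\epsilon$, such that $\kappa_1\ge c\epsilon(h+\epsilon)^{-3}\ge\epsilon$ where $h\le h_1$. Where $h\ge h_1$, we have $t=h/(\epsilon\psi)\to\infty$, and so $\kappa_1/\epsilon\to-h''+(W-\eta)h$ uniformly. For small $\epsilon$, therefore,
$$\mathrm{II}\ge\epsilon(1-2\eta\max h),\qquad H\ge c.$$
These bounds extend to the two tips by continuity.

**The eigenvalue.** By symmetry, $f(x)$ has boundary mean zero. On $M_\epsilon$ we have $t\le C/\epsilon$, so $\phi\le1+o(1)$. On the boundary, $\phi\to1$ for each $|x|<x_0$. Using Fatou's lemma for the denominator, we obtain
$$\sigma_1\le\frac{\int_I\int_0^{\epsilon h}f'^2A^{-1}\psi^q\phi^q\,dr\,dx}{\int_If^2\psi^q\,(A\phi^q)|_{r=\epsilon h}\,dx}\le\epsilon\left(\frac{\int_Ihf'^2\psi^q}{\int_If^2\psi^q}+o(1)\right).$$
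Rescale so that $\mathrm{II}\ge1$. Letting $\epsilon\to0$ and then $\eta\to0$ proves the proposition. ∎

*Proof of Theorem 2.* For $|\varphi|<\pi/2$, set
$$x=\sqrt{2(n-1)}\int_0^\varphi\cos^{n/2}\xi\,d\xi,\qquad\psi=\cos\varphi,\qquad h_*=\cos^n\varphi,\qquad f=\sin\varphi .$$
Then $x$ ranges over a bounded interval $(-x_*,x_*)$. For any function $v$,
$$2(n-1)\,h_*v_{xx}=v_{\varphi\varphi}+\tfrac n2\tan\varphi\;v_\varphi .$$
It follows that
$$2(n-1)Wh_*=q+\tfrac{nq}2\tan^2\varphi,\qquad2(n-1)h_*''=-n+\tfrac{nq}2\tan^2\varphi .$$
So $W>0$ and $-h_*''+Wh_*=1$. With $a=q+n/2$, integration by parts gives
$$\frac{\int h_*f'^2\psi^q\,dx}{\int f^2\psi^q\,dx}=\frac1{2(n-1)}\cdot\frac{\int\cos^{a+2}\varphi\,d\varphi}{\int\sin^2\varphi\cos^a\varphi\,d\varphi}=\frac{a+1}{2(n-1)}=c_n .$$

It remains to truncate. For $x_0<x_*$, solve $-h_0''+Wh_0=1$ with $h_0(\pm x_0)=0$. The solution is even. By the maximum principle and Hopf's lemma, $0<h_0\le h_*$ in the interior and the zeros at $\pm x_0$ are simple.

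For $\gamma>0$, let $F(v)=\sqrt{v^2+\gamma v}$ and $h=F(h_0)$. Since $F''\le0$, $F'\ge1$ and $F\ge vF'$,
$$-h''+Wh\ge F'(h_0)(-h_0''+Wh_0)\ge1 .$$
Also $h^2$ is smooth with simple zeros, so Proposition 2.1 applies. Let $\gamma\to0$ and then $x_0\to x_*$. The upper limit of the right side of (2.1) is at most $c_n$. ∎

## 3. The main inequality

From now on assume (1.1) with $\kappa=1$. Put
$$m=n-1,\qquad\theta=1-\tfrac1m\in[\tfrac12,1),\qquad\text{so that}\quad4c_n=4-\theta .$$
Fix $\Lambda\ge2$ with $H\ge\Lambda$.

### 3.1. Normal rays

Let $d=\operatorname{dist}(\cdot,\Sigma)$ and $e=\nabla d$. Up to a null set, $M$ is the disjoint union of the inward normal geodesics from points $z\in\Sigma$, each followed up to its cut distance $T(z)$. We call these the *rays*. A prime now denotes the derivative along a ray.

The volume element is $J(z,t)\,dt\,dz$, with $J(z,0)=1$. The function $k=-J'/J$ equals $H$ on $\Sigma$ and satisfies $k'=|\nabla^2d|^2+\mathrm{Ric}(e,e)\ge0$. Thus $k\ge\Lambda$. Also $\int_Mk\le|\Sigma|$. Define
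$$\delta\phi=-(\phi J)'/J=k\phi-\phi',\qquad\text{so that}\quad\delta(\phi\chi)=\chi\,\delta\phi-\phi\chi' .$$
Let $\phi$ be bounded and locally absolutely continuous on almost every ray, with $\delta\phi\in L^1$. Integrating along rays gives
$$\int_M\delta\phi\le\int_\Sigma\phi\quad\text{if }\phi\ge0,\qquad\int_M\delta\phi=\int_\Sigma\phi\quad\text{if }\phi J\to0\text{ as }t\to T.\tag{3.1}$$

Fix $0<\varepsilon<1/\Lambda$, which will tend to zero, and put
$$s=d+\varepsilon,\qquad p=s^{-1/2}.$$
On each ray define
$$\alpha=\frac{\sqrt s}{2J}\int_d^T(t+\varepsilon)^{-3/2}J(z,t)\,dt,\qquad\tau=1-\alpha,\qquad G=(4-2\theta)\alpha+\theta\alpha^2 .$$
Since $J'\le-\Lambda J$,
$$0\le\alpha\le1,\qquad s\alpha\le\frac1{2\Lambda},\qquad2\alpha\le G\le\tfrac72\alpha .\tag{3.2}$$
We have $\alpha J\to0$ at the end of each ray. On $\Sigma$, $\alpha\to1$ and $G\to4-\theta$ uniformly as $\varepsilon\to0$.

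By definition, $\delta(2p\alpha)=s^{-3/2}$. The product rule and the identity $\delta(\alpha^2)=2\alpha\,\delta\alpha-k\alpha^2$ then give
$$\delta\alpha=\frac\tau{2s},\qquad\delta(2s\alpha)=1-3\alpha,\qquad\delta G=\frac{2\tau-\theta\tau^2}s-\theta k\alpha^2 .\tag{3.3}$$

### 3.2. An auxiliary potential

Let $\mathcal L=-\Delta+2s^{-2}$, and let $V$ solve
$$\mathcal LV=-\tfrac53p\ \text{ in }M,\qquad V=-\tfrac43\varepsilon^{3/2}\ \text{ on }\Sigma .$$
Since $s$ is Lipschitz and positive, $V\in C^2(M)$, and $V\in W^{3,q}_{\rm loc}$ for all $q<\infty$.

**Lemma 3.1.** *We have $-\frac43s^{3/2}\le V\le0$ and $|\nabla V|\le\min\{2\sqrt s,\ 4/\sqrt\Lambda\}$.*

*Proof.* By (3.1), every nondecreasing $C^{1,1}$ function $\chi(s)$ satisfies, in the weak sense,
$$\mathcal L\chi\ge-\chi''+\Lambda\chi'+2s^{-2}\chi .\tag{3.4}$$
In particular $\mathcal L(\frac43s^{3/2})\ge\frac53p$, $\mathcal L(\frac{10}{3\Lambda}\sqrt s)\ge\frac53p$ and $\mathcal L(-1/s)\ge0$. The maximum principle yields
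$$\frac{4\varepsilon^{5/2}}{3s}\le-V\le\min\Big\{\frac43s^{3/2},\ \frac{10}{3\Lambda}\sqrt s\Big\}.$$
This proves the first claim. The lower bound and the first upper bound agree on $\Sigma$, so $|\nabla V|\le2\sqrt\varepsilon$ there.

Put $x=\Lambda s$ and $v=-Vs^{-3/2}$, so that $0\le v\le\min\{\frac43,\frac{10}{3x}\}$. We have
$$\nabla\Delta V=2s^{-2}\nabla V+(4v-\tfrac56)s^{-3/2}e .$$
Where $\nabla V\ne0$, Bochner's formula and $\mathrm{Ric}\ge0$ therefore give
$$s^{3/2}\mathcal L|\nabla V|\le|4v-\tfrac56|\le\tfrac92 .$$

Define the $C^{1,1}$ barrier
$$\chi=2\sqrt s\quad(x\le1),\qquad\chi=\frac4{\sqrt\Lambda}-\frac2{\Lambda\sqrt s}\quad(x\ge1).$$
By (3.4), $s^{3/2}\mathcal L\chi\ge\frac92$ for $x\le1$. For $x\ge1$,
$$s^{3/2}\mathcal L\chi\ge\Xi:=1+8x^{-1/2}-\tfrac52x^{-1}\ge1+\tfrac{11}2x^{-1/2}.$$
If $1\le x\le2$, then $\Xi>\frac92$. If $x\ge2$, the geometric mean of the two bounds for $v$ gives $4v\le\frac{17}2x^{-1/2}$. Hence
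$$\Xi-(4v-\tfrac56)\ge\tfrac{11}6-\tfrac12x^{-1/2}-\tfrac52x^{-1}>0,$$
and also $\Xi>\frac56$.

Thus $\mathcal L(|\nabla V|-\chi)\le0$ on the open set $\{|\nabla V|>\chi\}$, which does not meet $\Sigma$. By the weak maximum principle this set is empty. Finally, $\chi\le\min\{2\sqrt s,4/\sqrt\Lambda\}$. ∎

Define
$$R=s^{-2}V+\tfrac43p,\qquad b=R\sqrt s\in[0,\tfrac43],\qquad a=1-b\in[-\tfrac13,1],\qquad P=s\nabla R .$$
Then $R$ is Lipschitz, $R=0$ and $a=1$ on $\Sigma$, and
$$\Delta V=2R-p,\qquad\nabla V=sP-2a\sqrt s\,e.\tag{3.5}$$
We compute
$$\operatorname{div}(R\nabla V)=2R^2-Rp+|P|^2-2a\sqrt s\,R',\qquad\delta(a^2)=ka^2+2a\sqrt s\,R'+aRp .$$
Since $bRp=R^2$, the sum is
$$\operatorname{div}(R\nabla V)+\delta(a^2)=R^2+|P|^2+ka^2 .\tag{3.6}$$

### 3.3. The Neumann problem

Define
$$\Theta=\frac\tau m\,g+\alpha\,e\otimes e,\qquad\gamma=\operatorname{tr}\Theta=1+\frac\tau m,\qquad\mu=\Theta(e,e)=\alpha+\frac\tau m\in[0,1].$$
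Let $u_1$ be a first Steklov eigenfunction. Let $u=u_1-\text{const}$, with the constant chosen so that $\int_M\gamma pu=0$. Then $u$ is harmonic and is bounded independently of $\varepsilon$. Solve
$$\Delta U=D:=-\gamma pu\ \text{ in }M,\qquad U_\nu=0\ \text{ on }\Sigma .$$
The source is bounded, so $U\in W^{2,q}$ for all $q<\infty$. Put
$$X=\nabla U,\qquad B=\nabla^2U,\qquad N=B+pu\,\Theta,\qquad Y=2\nabla u-RX .$$
Note that $\operatorname{tr}N=0$. Put also
$$y=\langle X,e\rangle,\qquad\eta=py,\qquad\lambda=p\int_0^dp\mu\,dt\in[0,2],\qquad\zeta=\eta+\lambda u,$$
where the integral is taken along the ray. Then $\eta=\zeta=0$ on $\Sigma$, and $y'=B(e,e)=N(e,e)-pu\mu$. Consequently
$$2u'=\langle Y,e\rangle+b(\zeta-\lambda u),\qquad(\sqrt s\,\zeta)'=N(e,e)+\sqrt s\,\lambda u' .\tag{3.7}$$

**Proposition 3.2.** *As $\varepsilon\to0$,*
$$4\int_M|\nabla u|^2\ge\int_\Sigma Gu^2+\mathcal R-o(1),$$
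*where*
$$\begin{aligned}\mathcal R=\int_M\Big[&\theta\Lambda\alpha^2u^2+(1-\Lambda^{-1})|N|^2+|Y|^2-2|\nabla V||N||Y|\\&-5u^2-(2+\tfrac72\alpha)|u||Y|-\big((2+5\alpha)|u|+|Y|\big)|\zeta|\Big].\end{aligned}$$

*Proof.* **Step 1: Reilly's formula.** Approximating $D$ in $L^2$ by smooth functions of mean zero, we obtain from (1.2)
$$0\ge\int_M(|B|^2-D^2)+\int_\Sigma|X|^2 .\tag{3.8}$$
In particular $\int_\Sigma|X|^2=O(\log\frac1\varepsilon)$. Apply (3.1) to $a^2|X|^2$, and apply the divergence theorem to $|X|^2R\nabla V$. By (3.6),
$$\int_\Sigma|X|^2\ge\int_M\Big[(R^2+|P|^2+ka^2)|X|^2+2B(X,R\nabla V-a^2e)\Big].\tag{3.9}$$

**Step 2: a Rellich identity.** Consider the vector field
$$puX+\langle X,\nabla u\rangle\nabla V+\langle X,\nabla V\rangle\nabla u-\langle\nabla u,\nabla V\rangle X .$$
In its divergence, the terms containing $\nabla^2u$ and $\nabla^2V$ cancel in pairs. Using $\Delta u=0$ and $\Delta V+p=2R$, the divergence is
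$$2R\langle X,\nabla u\rangle+puD-\tfrac12s^{-3/2}uy+2B(\nabla u,\nabla V)-D\langle\nabla u,\nabla V\rangle .\tag{3.10}$$
On $\Sigma$, the field $X$ is tangent and $\nabla V$ is normal. So the integral of (3.10) equals $\int_\Sigma\langle X,\nabla u\rangle V_\nu$. This is $O\big((\varepsilon\log\frac1\varepsilon)^{1/2}\big)=o(1)$.

Insert (3.9) in (3.8), subtract twice the integral of (3.10), and add $4\int|\nabla u|^2$ to both sides. The result is
$$4\int_M|\nabla u|^2+o(1)\ge\int_M\Big[|Y|^2+(|P|^2+ka^2)|X|^2+I_1+I_2\Big],\tag{3.11}$$
where
$$I_1=|B|^2-D^2-2puD+s^{-3/2}uy,$$
$$I_2=-2B(Y,\nabla V)-2a^2B(X,e)+D\langle Y+RX,\nabla V\rangle .$$

**Step 3: the boundary term.** Substitute $B=N-pu\Theta$ and $N(e,e)=y'+pu\mu$ in $I_1$. The coefficient of $p^2u^2$ is
$$|\Theta|^2-2\alpha\mu+2\gamma-\gamma^2=1-\alpha^2+\frac{\tau^2}m=2\tau-\theta\tau^2 .$$
Using (3.3) and $\delta(2p\alpha)=s^{-3/2}$, we get
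$$\begin{aligned}I_1&=|N|^2+\frac{2\tau-\theta\tau^2}s\,u^2-2p\alpha uy'+s^{-3/2}uy\\&=|N|^2+\theta k\alpha^2u^2+2u'(Gu+\alpha\eta)+\delta(Gu^2+2\alpha u\eta).\end{aligned}$$
By (3.1), the last term integrates to $\int_\Sigma Gu^2$.

By (3.5), $pR\langle X,\nabla V\rangle=b\langle P,X\rangle-2ab\eta$. Hence
$$I_2=-2N(Y,\nabla V)-2a^2N(X,e)+u(2\Theta-\gamma g)(Y,p\nabla V)+Fu\eta-\gamma bu\langle P,X\rangle,$$
where $F=2a(\gamma b+a\mu)=2a(\gamma-a\tau)$.

**Step 4: pointwise estimates.** Completing squares and using $|a|\le1$ gives
$$ka^2|X|^2-2a^2N(X,e)\ge-\frac{|N|^2}\Lambda,\qquad|P|^2|X|^2-\gamma bu\langle P,X\rangle\ge-\frac{\gamma^2b^2}4u^2 .$$
The eigenvalues of $2\Theta-\gamma g$ are $\frac\tau m-1$ and $2\alpha+\frac\tau m-1$, and both lie in $[-1,1]$. Since $p|\nabla V|\le2$, the third term of $I_2$ is at least $-2|u||Y|$.

Put $\Gamma=G-\alpha\lambda\in[0,\frac72\alpha]$. By (3.7) and $\eta=\zeta-\lambda u$,
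$$\begin{aligned}Fu\eta+2u'(Gu+\alpha\eta)-\tfrac14\gamma^2b^2u^2={}&(\Gamma u+\alpha\zeta)\langle Y,e\rangle+b\alpha\zeta^2\\&+\big(F+b(G-2\alpha\lambda)\big)u\zeta-Ku^2,\end{aligned}$$
where $K=\lambda F+b\lambda\Gamma+\frac14\gamma^2b^2$.

The function $F$ is affine in $\tau$. It equals $2a$ at $\tau=0$ and $2a(1+\frac1m-a)$ at $\tau=1$, so $|F|\le2$. Also $|G-2\alpha\lambda|\le\frac72\alpha$. Hence the coefficient of $u\zeta$ has absolute value at most $2+5\alpha$.

We claim that $K\le5$. We have $\gamma\le1+\frac\tau2$ and $\lambda\Gamma\le\alpha\lambda(\frac72-\lambda)\le\frac{49}{16}(1-\tau)$.

- If $a\le0$, then $F\le0$, so $K\le\frac{49}{12}(1-\tau)+\frac49(1+\frac\tau2)^2$. This bound is convex in $\tau$ and is less than $5$ at $\tau=0$ and $\tau=1$.
- If $a\ge0$, then $K\le4a(1+\frac\tau2-a\tau)+4(1-a)(1-\tau)+\frac9{16}$. This bound is affine in $\tau$ and is less than $5$ at $\tau=0$ and $\tau=1$.

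Inserting these estimates in (3.11) proves the proposition. ∎

## 4. Proof of Theorem 3

Let $\|\cdot\|$ be the $L^2(M)$ norm, and put
$$\mathsf A=\|\alpha u\|,\quad\mathsf Y=\|Y\|,\quad\mathsf N=\|N\|,\quad\mathsf Z=\|\zeta\|,\quad\mathsf W=\|2u'\| .$$
The first identity in (3.7) gives
$$\mathsf W\le\mathsf Y+\tfrac83\|u\|+\tfrac43\mathsf Z .\tag{4.1}$$
The second identity, together with (3.1) applied to $\zeta^2$, gives
$$\int_M(k+p^2)\zeta^2\le\int_M2p|\zeta||N|+2\mathsf Z\mathsf W .\tag{4.2}$$

### Part (i)

Take $\Lambda=98/\theta>98$. By (4.2), $98\mathsf Z^2\le\mathsf N^2+2\mathsf Z\mathsf W$, so
$$\mathsf Z\le\frac{\mathsf N}{\sqrt{98}}+\frac{2\mathsf W}{98}\le0.102\,\mathsf N+0.021\,\mathsf W .\tag{4.3}$$
Apply (3.1) to $2s\alpha u^2$. By (3.2) and (3.3),
$$\|u\|^2=\int_M(3\alpha u^2+4s\alpha uu')+O(\varepsilon)\le\|u\|\Big(3\mathsf A+\frac{\mathsf W}{98}\Big)+O(\varepsilon).$$
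We have $\|u\|^2\ge v_0:=\min_{c\in\mathbb R}\|u_1-c\|^2>0$, and $v_0$ is independent of $\varepsilon$. So for small $\varepsilon$,
$$\|u\|\le3.01\,\mathsf A+0.011\,\mathsf W .\tag{4.4}$$
Inserting (4.3) and (4.4) in (4.1) gives $\mathsf W\le9\mathsf A+1.1\mathsf Y+0.15\mathsf N$. Therefore
$$\|u\|\le3.11\mathsf A+0.013\mathsf Y+0.002\mathsf N,\qquad\mathsf Z\le0.19\mathsf A+0.024\mathsf Y+0.106\mathsf N .\tag{4.5}$$

The integral of the second line of $\mathcal R$ has absolute value at most
$$5\|u\|^2+(2\|u\|+3.5\mathsf A)\mathsf Y+(2\|u\|+5\mathsf A+\mathsf Y)\mathsf Z .$$
By (4.5), this is at most
$$51\mathsf A^2+0.06\mathsf Y^2+0.001\mathsf N^2+10.6\mathsf{AY}+1.3\mathsf{AN}+0.12\mathsf{YN}.$$
Lemma 3.1 gives $2|\nabla V|\le8/\sqrt{98}<0.81$. Hence
$$\mathcal R\ge47\mathsf A^2+0.94\mathsf Y^2+0.98\mathsf N^2-10.6\mathsf{AY}-1.3\mathsf{AN}-0.93\mathsf{YN}.$$
Now use
$$10.6\mathsf{AY}\le44\mathsf A^2+0.64\mathsf Y^2,\quad1.3\mathsf{AN}\le2.5\mathsf A^2+0.17\mathsf N^2,\quad0.93\mathsf{YN}\le0.28\mathsf Y^2+0.78\mathsf N^2 .$$
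Together with (4.5) and the Cauchy–Schwarz inequality, these give
$$\mathcal R\ge0.5\mathsf A^2+0.02\mathsf Y^2+0.03\mathsf N^2\ge\frac{\|u\|^2}{20}\ge\frac{v_0}{20}.$$
Since $u_1$ has boundary mean zero, $\int_\Sigma u^2\ge\int_\Sigma u_1^2$. Letting $\varepsilon\to0$ in Proposition 3.2 yields
$$4\sigma_1\int_\Sigma u_1^2\ge(4-\theta)\int_\Sigma u_1^2+\frac{v_0}{20}.$$
Thus $\sigma_1>c_n$. ∎

### Part (ii)

Write $r=r_M$, and take $\Lambda=2$ and $\varepsilon<r$, so that $s\le2r$. Here $C$ denotes absolute constants. By enlarging the constant in the statement, we may assume that $r$ is smaller than any fixed absolute constant.

In (4.2), use $2p|\zeta||N|\le\frac12p^2\zeta^2+2|N|^2$. This gives $\mathsf Z^2/(4r)\le2\mathsf N^2+2\mathsf Z\mathsf W$. With (4.1) it follows that
$$\mathsf Z\le C\sqrt r\,(\mathsf N+\mathsf Y+\|u\|).$$
Also $|\nabla V|\le2\sqrt{2r}$. So for small $r$,
$$\mathcal R\ge\tfrac12\mathsf N^2+\mathsf Y^2-5\|u\|^2-\tfrac{11}2\|u\|\mathsf Y-C\sqrt r\,(\mathsf N^2+\mathsf Y^2+\|u\|^2)\ge-C\|u\|^2 .$$
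Since $J$ is decreasing, integration along rays gives $\|u\|^2\le2r\int_\Sigma u^2+r^2\int_M|\nabla u|^2$. Proposition 3.2 becomes
$$(4+Cr^2)\int_M|\nabla u|^2\ge\int_\Sigma(G-Cr)u^2-o(1).$$
Letting $\varepsilon\to0$ gives $\sigma_1\ge c_n-Cr$. ∎

## 5. The constant 1/2 is not sharp in any dimension

The remaining ingredient is a bound on the mean distance to the boundary.

**Lemma 5.1.** *Under (1.1), $\displaystyle\frac1{|M|}\int_Md\le4\frac{|M|}{|\Sigma|}$.*

*Proof.* Extend $J(z,\cdot)$ by zero from $T(z)$ onward. Then the Stieltjes measure $-dJ(z,\cdot)$ is a probability measure on $(0,T(z)]$. Equip the triples $(z,\varrho,t)$, where $0<t<\varrho$, with the probability measure
$$|M|^{-1}\,dt\,(-dJ(z,\varrho))\,dz .$$
The point at distance $t$ on the ray from $z$ is distributed according to normalized volume. The ratio $t/\varrho$ is uniform on $(0,1)$ and independent of $\varrho$. Also $\mathbb E\varrho^{-1}=|\Sigma|/|M|$.

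For a smooth function $f$, solve $\Delta U=f(d)-\mathbb Ef(t)$ with $U_\nu=0$. Integrating by parts, first on $M$ and then in $t\in(0,\varrho)$, gives
$$\operatorname{Var}f(t)=-\mathbb E\big[f'(t)\langle\nabla U,e\rangle\big]=\mathbb E\big[(f(t)-f(\varrho))\,\nabla^2U(e,e)\big].$$
By (1.2), $\mathbb E|\nabla^2U|^2\le\operatorname{Var}f(t)$. Hence $\operatorname{Var}f(t)\le\mathbb E(f(t)-f(\varrho))^2$, which is equivalent to
$$\mathbb E\big[2f(t)f(\varrho)-f(\varrho)^2\big]\le(\mathbb Ef(t))^2 .$$
Take $f(t)=(t+\varepsilon)^\xi$ with $0<|\xi|\le\frac12$, and let $\varepsilon\to0$. This gives
$$(1-\xi^2)\,\mathbb E\varrho^{2\xi}\le(\mathbb E\varrho^\xi)^2 .$$

We iterate as in Aida–Stroock [AS]. The function $\Phi(\xi)=\xi^{-1}\log\mathbb E\varrho^\xi$ extends continuously to $\xi=0$, and it satisfies $|\Phi(2\xi)-\Phi(\xi)|\le|\xi|$. Summing over $\xi=\pm2^{-i}$, $i\ge1$, gives $\Phi(1)-\Phi(-1)\le2$. So $\mathbb E\varrho\cdot\mathbb E\varrho^{-1}\le\exp2<8$. Since $\mathbb Et=\frac12\mathbb E\varrho$, the lemma follows. ∎

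*Proof of Theorem 1(b).* The upper bound follows from Theorem 2. For the lower bound, suppose that $\sigma_1\to\frac12$ along a sequence of $n$-manifolds satisfying (1.1) with $\kappa=1$.

Since $k\ge2$, applying (3.1) to $\phi^2$ gives, for Lipschitz $\phi$,
$$\int_M\phi^2\le\int_M|\nabla\phi|^2+\int_\Sigma\phi^2 .\tag{5.1}$$

**The ratio $|M|/|\Sigma|$ tends to zero.** Let $u$ be a first eigenfunction and $w=|\nabla u|$, normalized by $\int_\Sigma w^2=1$. Since $H\ge2$ and $\sigma_1\ge\frac12$,
$$\int_\Sigma Hu_\nu^2\ge2\sigma_1\int_Mw^2\ge\int_Mw^2 .$$
So (1.2), applied to $u$, gives
$$\int_M(|\nabla w|^2+w^2)\le2\sigma_1-1\to0 .$$
Let $\bar w$ be the mean of $w$ on $\Sigma$. Then $\int_\Sigma(w-\bar w)^2\le2\int_M|\nabla w|^2\to0$, so $\bar w^2|\Sigma|\to1$. By (5.1), $\int_M(w-\bar w)^2\to0$, so $\bar w^2|M|\to0$. Hence $|M|/|\Sigma|\to0$.

**The diameter stays bounded.** This is known; see Fujitani [F], whose approach we recall. Apply (1.2) to a first nonconstant Neumann eigenfunction, and apply (5.1) to the length of its gradient. This shows that the first nonzero Neumann eigenvalue is at least $1$. Because $\Sigma$ is convex, the Bishop–Gromov inequality holds on $M$. Testing with cutoff functions on two disjoint balls of radius $\frac12\operatorname{diam}M$ bounds the same eigenvalue above by $C_n(\operatorname{diam}M)^{-2}$.

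**Conclusion.** Apply the Bishop–Gromov inequality to the ball of radius $r_M/2$ about a point where $d=r_M$. With Lemma 5.1,
$$\frac{r_M}2\Big(\frac{r_M}{2\operatorname{diam}M}\Big)^n\le\frac1{|M|}\int_Md\le4\frac{|M|}{|\Sigma|}\to0 .$$
So $r_M\to0$. Theorem 3(ii) now gives $\liminf\sigma_1\ge c_n>\frac12$, a contradiction. ∎
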